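# Negatively pinched Kähler metrics and finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bracci, Gaussier and Zimmer conjectured that a smoothly bounded pseudoconvex domain has finite type if and only if it carries a complete Kähler metric whose holomorphic bisectional curvature is negatively pinched near the boundary. We prove that the curvature condition implies finite type in every dimension, with the sharp bound that the D'Angelo type is at most the pinching ratio. We prove the converse in $\mathbb C^2$ and for convex domains in $\mathbb C^n$. Since the converse is known to fail in $\mathbb C^3$, this settles the conjecture. We also answer their question whether asymptotically constant negative holomorphic sectional curvature forces strong pseudoconvexity.

## 1. Introduction

For a Kähler metric $g$, write
$$|X|_g^2=\sum g_{i\bar j}X_i\bar X_j,\qquad \operatorname{Bis}(X,Y)=\frac{2R(X,\bar X,Y,\bar Y)}{|X|_g^2|Y|_g^2},\qquad H(X)=\operatorname{Bis}(X,X).$$
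With this normalization the metric $|dw|/(1-|w|^2)$ on the unit disc $\mathbb D$ has $H=-4$. Bounds on $H$ bound the whole curvature tensor. So the bisectional curvature is negatively pinched exactly when, for some $A,B>0$,
$$H\ge -A,\qquad \operatorname{Bis}\le -B. \tag{1}$$

The following two problems are posed in [BGZ].

**Conjecture.** A bounded pseudoconvex domain with $C^\infty$ boundary has a complete Kähler metric with negatively pinched bisectional curvature near the boundary if and only if it has finite type.

**Question.** Suppose a bounded domain with $C^k$ boundary, $k>2$, has a complete Kähler metric for which $H$ tends to a negative constant at the boundary. Is it strongly pseudoconvex?

### Previous results

*Curvature implies finite type.* Yang [Ya] showed that the polydisc has no complete Kähler metric satisfying (1). Bracci, Gaussier and Zimmer [BGZ] proved this direction of the Conjecture for convex domains, without an explicit bound on the type.

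*Existence.* Such metrics were known on strongly pseudoconvex domains [Kl, Ba] and on special weakly pseudoconvex domains such as the Thullen domains [Bl]. Bracci and Gaussier [BG] observed that an example of Fornæss and Rong [FR] obstructs existence in $\mathbb C^3$. They raised the problem again in $\mathbb C^2$.

*The Question.* The answer is yes for convex domains with $C^{2,\alpha}$ boundary, with a non-explicit pinching constant that depends on the dimension [Z, BGZ]. Characterizations of this kind for finite type domains in $\mathbb C^2$ are in [LPW]. The answer is no for $C^2$ boundaries [FW, BGZ]. The analogous question for the squeezing function is the subject of Qin's recent preprint [Q].

### New results

Let $\delta$ denote the signed Euclidean distance to $\partial\Omega$, positive in $\Omega$.

**Theorem A.** *Let $\Omega\subset\mathbb C^n$, $n\ge2$, be a bounded domain with $C^2$ boundary. Let $g$ be a complete Kähler metric on $\Omega$ satisfying (1) outside a compact set.*

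1. *For every $0<\beta<B/A$ there is $c>0$ with $|X|_g\ge c\,\delta(z)^{-\beta}|X|$ for all $z\in\Omega$ and $X\in\mathbb C^n$.*
2. *If a nonconstant holomorphic germ $\gamma$ with $\gamma(0)=p\in\partial\Omega$ satisfies $|\delta\circ\gamma|=O(|\gamma-p|^q)$, then $q\le A/B$. In particular, if $\partial\Omega$ is smooth, its D'Angelo type is at most $A/B$ at every point.*
3. *If $\partial\Omega$ is smooth, the $\bar\partial$-Neumann problem on $(0,1)$-forms satisfies a subelliptic estimate of every order less than $B/A$.*

*The bound is sharp: for each integer $m\ge1$, the domain $\{|z|^{2m}+|w|^2<1\}$, of type $2m$, carries such a metric with $A/B=2m$.*

**Theorem B.** *Let $\Omega$ be a smoothly bounded domain of finite type that is either pseudoconvex in $\mathbb C^2$ or convex in $\mathbb C^n$. Let $K$ be its Bergman kernel. Then*
$$z\longmapsto\int_\Omega\frac{|K(z,a)|^2}{K(a,a)}\,dV(a)$$
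*is the potential of a complete Kähler metric whose bisectional curvature is negatively pinched on all of $\Omega$.*

Thus **the Conjecture is true in $\mathbb C^2$ and for convex domains, and its "only if" part is true in general.** For completeness, Section 6 gives a short version of the known counterexample to the "if" part, valid for every $n\ge3$.

**Theorem C.** *Let $\Omega\subset\mathbb C^n$, $n\geq 2$, be a bounded domain with a complete Kähler metric satisfying $-A\le H\le -A'<0$ outside a compact set. Then $\Omega$ is strongly pseudoconvex in each of the following cases:*

* *$\partial\Omega$ is $C^{2,\alpha}$, $0<\alpha\le1$, and $A'/A>\frac12+\frac1{2+\alpha}$;*
* *$\partial\Omega$ is $C^4$ and $A'/A>\frac34$.*

*In particular, the answer to the Question is yes.*

### The method

Savale and Xiao [SX] extract information about the type from an interior curvature hypothesis by approaching the boundary along *critically tangent* paths. These are paths with the highest order of tangency at which the local model still controls the error terms. They apply this idea to Einstein Bergman metrics in $\mathbb C^2$, using a kernel expansion that presupposes finite type.

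We work with analytic discs, and need no expansion. A disc centred at depth $s^2$ is moved through a region of the complex normal direction that is tangent to the boundary to second order, the critical order for a $C^2$ boundary. Negative curvature forces the disc to be intrinsically small when its centre reaches depth $s$. Iterating gives Theorem A(1). Testing this estimate along the critically tangent paths of [SX] then bounds the type.

## 2. The local setting

Theorems A and C are proved locally. Fix $p\in\partial\Omega$ and a Euclidean ball $U$ centred at $p$. In Sections 2 and 3 we assume only that $\Omega\cap U$ is pseudoconvex, that $\partial\Omega\cap U$ is $C^2$, and that $g$ is a Kähler metric on $\Omega\cap U$ satisfying (1) and the following two conditions.

* **(H1)** $|X|_g\ge c|X|$ for some $c>0$.
* **(H2)** Every path in $\Omega\cap U$ converging to a point of $\partial\Omega\cap U$ has infinite $g$-length.

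The hypotheses of Theorem A imply all of these for small $U$. A domain with $C^1$ boundary and a complete Kähler metric is pseudoconvex [O1]. The Ricci curvature is bounded below, so Yau's Schwarz lemma [Yau], applied to the coordinate functions, gives (H1). Completeness gives (H2).

We rescale $g$ so that **$A=4$**. The symbols $\lesssim$ and $\approx$ denote inequalities up to uniform positive constants.

### Three standard facts

For unit vectors $X,Y$, put $Z_\theta=X+e^{i\theta}Y$. The Kähler symmetries give
$$\frac1{2\pi}\int_0^{2\pi}|Z_\theta|_g^4\,H(Z_\theta)\,d\theta=H(X)+H(Y)+4\operatorname{Bis}(X,Y). \tag{2}$$
Averaging over orthonormal pairs shows that the mean of $\operatorname{Bis}$ on such pairs is half the mean of $H$. Hence $B\le A/2=2$.

Since $H\le-B$, the Ahlfors–Schwarz lemma gives
$$|f'(0)|_g\le 2/\sqrt B\qquad\text{for every holomorphic }f:\mathbb D\to\Omega\cap U. \tag{3}$$

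If $\psi:\mathbb D\to\Omega\cap U$ is holomorphic and $Y\not\equiv0$ is a holomorphic vector field along $\psi$, then
$$\Delta\log|Y|_g\ge B\,|\psi'|_g^2 \tag{4}$$
in the sense of distributions. This is the curvature inequality for a holomorphic section of $\psi^*T^{1,0}$. Its use to obstruct product structures goes back to Yang [Ya].

### Discs of uniform size

The first lemma is a weak form of the existence of quasi-coordinates; compare [WY].

**Lemma 1.** *For each neighbourhood $V\Subset U$ of $p$ there is $c>0$ with the following property. If $z\in\Omega$ is close enough to $p$ and $X$ is a $g$-unit vector at $z$, there is a holomorphic $f:2\mathbb D\to\Omega\cap V$ with $f(0)=z$ and $f'(0)=cX$.*

*Proof.* By (H1), (H2) and bounded curvature, $\exp_z$ is a local diffeomorphism from a ball of uniform radius into $\Omega\cap V$. Pull back $g$ and the complex structure $J$ to this ball.

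By [JK], there are harmonic coordinates of uniform size about its centre in which the metric is uniformly equivalent to the Euclidean one and uniformly bounded in $C^{1,1/2}$. Since $\nabla J=0$, the tensor $J$ is also uniformly bounded in $C^{1,1/2}$. After a linear change of coordinates and a fixed dilation, $J$ is standard at $0$ and as close as we wish to the standard structure in $C^{1,1/2}$ on the unit ball.

The equation for $J$-holomorphic discs is then $f_{\bar\zeta}+Q(f)\overline{f_\zeta}=0$, where $Q(0)=0$ and $\|Q\|_{C^{1,1/2}}$ is small. Let $T:C^{1/2}(\overline{\mathbb D})\to C^{1,1/2}(\overline{\mathbb D})$ be the Cauchy transform, and set
$$T_0\phi=T\phi-(T\phi)(0)-\zeta\,(T\phi)_\zeta(0).$$
As in [NW], for all $v$ in a fixed small ball, the map
$$f\longmapsto\zeta v-T_0\big(Q(f)\overline{f_\zeta}\big)$$
is a contraction of a fixed small ball in $C^{1,1/2}(\overline{\mathbb D})$. Its fixed point is $J$-holomorphic, with $f(0)=0$ and $f'(0)=v$. Compose with $\exp_z$ and rescale $\zeta$. ∎

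### A lower bound for lengths

The next lemma is the local form of a theorem of Diederich and Fornæss [DF1].

**Lemma 2.** *For each $0<\eta<1$ there are a neighbourhood $V_\eta\Subset U$ of $p$ and a $C^2$ plurisubharmonic function $u$ on $\Omega\cap V_\eta$ with $-u\approx\delta^\eta$.*

*Proof.* Near $p$, the function $\delta$ is $C^2$, and $v=-\log\delta$ is plurisubharmonic in $\Omega$. So $-\partial\bar\partial\delta(X,\bar X)\ge0$ when $\partial\delta(X)=0$. For a general Euclidean unit vector $X$ it follows that $-\partial\bar\partial\delta(X,\bar X)\ge-C|\partial\delta(X)|$. Writing $x=|\partial v(X)|$, we get $\partial\bar\partial v(X,\bar X)\ge x^2-Cx$.

Put $\phi=\eta v+M|z-p|^2$. For $|z-p|<1/M$,
$$\partial\bar\partial\phi(X,\bar X)-|\partial\phi(X)|^2\ge \eta x^2-Cx+M-(\eta x+1)^2.$$
If $M$ is large, the right side is nonnegative for all $x\ge0$. Take $u=-e^{-\phi}$. ∎

Write $\mathcal B(x,r)$ for the closed $g$-ball, and put $\kappa(r)=\log\tanh r$. We need the plurisubharmonic version of G. Liu's three-circle theorem [L].

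**Lemma 3.** *Suppose $\exp_x$ is defined on the ball of radius $2R$. Let $u<0$ be $C^2$ and plurisubharmonic near $\mathcal B(x,R)$, and put $m(x,r)=\min_{\mathcal B(x,r)}(-u)$. Then for $0<r_1<r_2<R$,*
$$m(x,r_2)\ge\frac{\kappa(R)-\kappa(r_2)}{\kappa(R)-\kappa(r_1)}\,m(x,r_1). \tag{5}$$

*Proof.* The ball $\mathcal B(x,R)$ is compact, and its points are joined to $x$ by minimizing geodesics. Let $r=d_g(x,\cdot)$, and let $e=\nabla r$ where $r$ is smooth. Along a minimizing geodesic, $Je$ is parallel. Since $H\ge-4$, the index lemma gives $\operatorname{Hess}r(Je,Je)\le2\coth2r$.

For $\lambda>1$ put $\kappa_\lambda(r)=\kappa(\lambda r)$. The trace of $\operatorname{Hess}\kappa_\lambda(r)$ on the plane spanned by $e,Je$ is at most
$$\kappa_\lambda''+2\coth(2r)\,\kappa_\lambda'=\kappa_\lambda'\,\big(2\coth2r-2\lambda\coth2\lambda r\big)<0.$$
The corresponding trace for $u$ is nonnegative, because $g$ is Kähler. Hence for $c>0$ the function $u-c\kappa_\lambda(r)$ has no local maximum in $\{r_1<r<R\}$. At a cut point, use Calabi's upper support function $\epsilon+d_g(x_\epsilon,\cdot)$, where $x_\epsilon$ lies at distance $\epsilon$ from $x$ on a minimizing geodesic. The strict inequality persists for small $\epsilon$.

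Letting $\lambda\downarrow1$, we conclude that $\max_{\mathcal B(x,r)}u=-m(x,r)$ is a convex function of $\kappa(r)$. Since $m(x,R)>0$, this gives (5). ∎

We will improve the following two statements in turn. Each is understood to hold on $\Omega\cap V$, for some neighbourhood $V$ of $p$ on which $\delta<e^{-e}$, and with some constant $C$.

* **E($\beta$):** $\ |X|\le C\,\delta^\beta\,|X|_g$.
* **L($\mu$):** every path in $\Omega\cap V$ from $x$ to $y$ has $g$-length at least
$$\mu\log\frac{\delta(x)}{\delta(y)}-C\log\log\frac1{\delta(x)}.$$

Each statement implies the same statement for smaller positive parameters. Note that E(0) is (H1).

**Lemma 4.** *L($\mu_0$) holds for some $\mu_0>0$. If E($\beta$) holds for some $\beta>0$, then L($\mu$) holds for every $0<\mu<1/2$.*

*Proof.* Fix $\eta$, $V_\eta$ and $u$ as in Lemma 2. Call $R$ *admissible* if, for all $x\in\Omega$ close enough to $p$, every path of length at most $2R$ starting at $x$ stays in $V_\eta$. By (H1) and (H2), $\exp_x$ is then defined on the ball of radius $2R$. By (H1), all small $R$ are admissible.

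Let $R=T+2b$ be admissible, with $T,b>0$. By (H1), $\delta\ge\delta(x)/2$ on $\mathcal B(x,c'\delta(x))$ for a fixed $c'>0$. Applying (5) with $r_1=c'\delta(x)$ and $r_2=b$ gives, for $x$ near $p$,
$$m(x,b)\gtrsim\frac{\delta(x)^\eta}{\log(1/\delta(x))}.$$
Applying (5) with $r_1=b$ and $r_2=T+b$ gives
$$m(x',b)\ge q\,m(x,b)\quad\text{if } d_g(x,x')\le T,\qquad q=\frac{\kappa(T+2b)-\kappa(T+b)}{\kappa(T+2b)-\kappa(b)}\in(0,1).$$
Take a path of length $\ell$ from $x$ to $y$ that stays near $p$. Cut it into at most $\ell/T+1$ pieces of length at most $T$. Then
$$\delta(y)^\eta\gtrsim m(y,b)\gtrsim q^{\ell/T}\frac{\delta(x)^\eta}{\log(1/\delta(x))}.$$
This is L($\mu$) with
$$\mu=\frac{\eta T}{\log(1/q)}, \tag{6}$$
which proves the first assertion.

Now assume E($\beta$) with $\beta>0$. We claim that every $R$ is admissible. Choose $V\subset V_\eta$ on which E($\beta$) and L($\mu_0$) both hold. Let $y$ be a point on a path in $\Omega\cap V$ of length at most $2R$ starting at $x$. Applying L($\mu_0$) to the reversed path gives
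$$\mu_0\log\delta(y)-C\log\log(1/\delta(y))\le2R+\mu_0\log\delta(x).$$
So $\delta(y)\to0$ uniformly as $x\to p$. By E($\beta$), the Euclidean length of the path tends to $0$. The path therefore cannot reach $\partial V$ when $x$ is near $p$, which proves the claim.

Take $b=1$ and let $T\to\infty$. Then $q\approx e^{-2T}$, so (6) tends to $\eta/2$. Finally let $\eta\to1$. ∎

## 3. The main estimate

Let $\nu$ be the inward unit normal at $p$, and put $\chi(z)=2\,\partial\delta_z(\nu)$. This is a $C^1$ function with $\chi(p)=1$. For $z$ near $p$ and small $w\in\mathbb C$,
$$\delta(z+w\nu)=\delta(z)+\operatorname{Re}\big(w\chi(z)\big)+O(|w|^2). \tag{7}$$
Our tangent region is the disc
$$D_r=\{w\in\mathbb C:\ |w|^2<2r\operatorname{Re}w\}.$$

The next lemma replaces convexity. It extends every small analytic disc to a family parametrized by $D_r$, however close the disc is to the boundary.

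**Lemma 5.** *Let $r>0$ be small enough, and let $f:2\mathbb D\to\Omega\cap\{|z-p|<r\}$ be holomorphic. There is a function $h$, holomorphic on $\mathbb D$ and continuous on $\overline{\mathbb D}$, with $|h|\le2$, such that*
$$F(\zeta,w)=f(\zeta)+w\,h(\zeta)\,\nu$$
*maps $\overline{\mathbb D}\times D_r$ into $\Omega\cap\{|z-p|<5r\}$. Moreover, with $C$ independent of $f$,*
$$\tfrac12\operatorname{Re}w\le\delta(F(0,w))\le2\delta(f(0))+C\operatorname{Re}w. \tag{8}$$

*Proof.* By Cauchy's estimate, $|f'|\le r$ on $\overline{\mathbb D}$. Hence $\vartheta=\arg(\chi\circ f)$ has $C^1$ norm $O(r)$ on the unit circle. Let $G$ be holomorphic on $\mathbb D$, with $\operatorname{Im}G=-\vartheta$ on the circle and $\operatorname{Re}G(0)=0$. The conjugate function of a $C^1$ function is continuous and is bounded by a constant times its $C^1$ norm. So $G$ is continuous on $\overline{\mathbb D}$ and $G=O(r)$.

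Put $h=e^G$. Then $h\cdot(\chi\circ f)=1+O(r)$ on $\overline{\mathbb D}$, and this function is real on the circle. For small $r$ we have $|h|\le2$, and hence $|F-p|<5r$.

Let $w\in D_r$, and suppose that $|\zeta|=1$ or that $w$ is real. Then (7) gives
$$\delta(F(\zeta,w))\ge\delta(f(\zeta))+(1-O(r))\operatorname{Re}w-O(|w|^2)\ge\tfrac12\operatorname{Re}w. \tag{9}$$

Let $W$ be the set of $w\in D_r$ with $F(\overline{\mathbb D},w)\subset\Omega$. It is open, and by (9) it contains the real points of $D_r$. For $w\in W$, the function $-\log\delta(F(\cdot,w))$ is subharmonic. So the bound $\delta\circ F\ge\frac12\operatorname{Re}w$ extends from the circle to all of $\overline{\mathbb D}$. This bound shows that $W$ is closed in $D_r$. Thus $W=D_r$, and the lower bound in (8) holds.

Finally, $D_r$ is invariant under conjugation, and (7) gives
$$\delta(F(0,w))+\delta(F(0,\bar w))\le2\delta(f(0))+C\operatorname{Re}w.$$
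Both terms on the left are positive, which gives the upper bound. ∎

**Proposition 6.** *Suppose E($\beta$) and L($\mu$) hold, where $0\le\beta\le\frac12$ and $0<\mu\le\frac12$. Then E($\beta'$) holds for every $0<\beta'<\frac12(\beta+B\mu^2)$.*

*Proof.* Fix $r$ so small that Lemma 5 applies and both hypotheses hold on $\Omega\cap\{|z-p|<5r\}$. Constants may depend on $r$. Let $z\in\Omega$ be close to $p$, and let $X$ be a $g$-unit vector at $z$. Put
$$s=\delta(z)^{1/2},\qquad \Lambda=\log(1/s).$$
Take $f$ from Lemma 1, with image in $\{|\cdot-p|<r\}$, $f(0)=z$ and $f'(0)=cX$. Take $h$ and $F$ from Lemma 5.

Since $D_r=\{\operatorname{Re}(1/w)>1/(2r)\}$, the formula
$$w(\xi)=\Big(\frac1{2r}+\frac1s\,\frac{1+\xi}{1-\xi}\Big)^{-1}$$
defines a conformal map of $\mathbb D$ onto $D_r$. Set
$$\psi(\xi)=F(0,w(\xi)),\qquad \lambda(\xi)=|\psi'(\xi)|_g,$$
$$Y(\xi)=\partial_\zeta F(0,w(\xi))=cX+w(\xi)h'(0)\nu.$$
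Then $Y$ is a holomorphic vector field along $\psi$. Applying (3) to the discs $F(\cdot,w)$ gives $|Y|_g\le2/\sqrt B$ on $\mathbb D$.

*Step 1: depths.* For $|\xi|\le1/e$ we have $\operatorname{Re}w(\xi)\approx s$. By (8),
$$\delta(\psi(\xi))\approx s\qquad(|\xi|\le1/e). \tag{10}$$
For all $\xi$ we have $|w(\xi)|\le s|1-\xi|/|1+\xi|$, and therefore
$$\operatorname{Re}w=|w|^2\operatorname{Re}\frac1w\le\frac{2s^2/r+s(1-|\xi|^2)}{|1+\xi|^2}.$$
By (8) again,
$$\delta(\psi(\xi))\lesssim\frac{s^2}{|1+\xi|^2}\qquad(|\xi|=e^{-s}). \tag{11}$$

*Step 2: lengths.* Let $\ell(\theta)=\int_{1/e}^{e^{-s}}\lambda(te^{i\theta})\,dt$. By L($\mu$), (10) and (11),
$$\ell(\theta)\ge\mu\Lambda+2\mu\log|1+e^{-s+i\theta}|-C\log\Lambda.$$
The middle term has mean zero in $\theta$. So the mean of $\ell$ is at least $\mu\Lambda-C\log\Lambda$, which is positive for $z$ near $p$. Also
$$\int_{1/e}^{e^{-s}}\frac{dt}{t\log(1/t)}=\Lambda.$$
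The Cauchy–Schwarz inequality, first in $t$ and then in $\theta$, now gives
$$\frac1{2\pi}\int_{\mathbb D}\lambda^2\log\frac1{|\xi|}\,dA\ \ge\ \frac1{2\pi\Lambda}\int_0^{2\pi}\ell(\theta)^2\,d\theta\ \ge\ \mu^2\Lambda-C\log\Lambda. \tag{12}$$

*Step 3: curvature.* If $Y(0)\ne0$, Jensen's formula together with (4) and (12) gives
$$\log|Y(0)|_g\le\log\frac2{\sqrt B}-\frac B{2\pi}\int_{\mathbb D}\lambda^2\log\frac1{|\xi|}\,dA\le-B\mu^2\Lambda+C\log\Lambda.$$
So $|Y(0)|_g\le\Lambda^Cs^{B\mu^2}$. This also holds if $Y(0)=0$.

The vector $Y(0)$ is based at $\psi(0)$, whose depth is comparable to $s$. Hence E($\beta$) gives $|Y(0)|\lesssim\Lambda^Cs^{\beta+B\mu^2}$. Since $|w(0)|\le s$ and $|h'(0)|\le2$,
$$c|X|\le|Y(0)|+2s\lesssim\Lambda^Cs^{\beta+B\mu^2}.$$
The last step uses $\beta+B\mu^2\le1$, which follows from $B\le2$. As $s=\delta(z)^{1/2}$, the proposition follows. ∎

**Theorem 7.** *In the local setting of Section 2, E($\beta$) holds for every $0<\beta<B/A$.*

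*Proof.* Let $\beta_*$ be the supremum of those $\beta\in[0,\frac12]$ for which E($\beta$) holds. Proposition 6, applied to E(0) and L($\mu_0$), gives $\beta_*>0$. By Lemma 4, L($\mu$) then holds for every $0<\mu<\frac12$. Proposition 6 now gives $\beta_*\ge\frac12(\beta_*+B/4)$. Thus $\beta_*\ge B/4=B/A$. ∎

## 4. Proofs of Theorems A and C

### Theorem A(1)

This follows from Theorem 7 and the compactness of $\overline\Omega$.

### Theorem A(2)

We may assume $q>0$. Let $k$ be the vanishing order of $\gamma-p$. For a large fixed $M$ and small $\tau>0$, put
$$f_\tau(\zeta)=\gamma(\tau+\tau\zeta)+M\tau^{kq}\nu,\qquad\zeta\in\mathbb D.$$
By (7), $\delta\circ f_\tau\approx\tau^{kq}$, so $f_\tau$ maps into $\Omega\cap U$. The centres $f_\tau(0)$ trace a critically tangent path as in [SX]: the depth is the $q$-th power of the displacement along $\gamma$.

By (3) and E($\beta$),
$$\tau^k\approx|f_\tau'(0)|\lesssim\tau^{kq\beta}.$$
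Letting $\tau\to0$ gives $q\beta\le1$ for every $\beta<B/A$. Hence $q\le A/B$.

### Theorem A(3)

We use Catlin's criterion [C1] in the form given by Straube [S]. If near $p$ there is a bounded plurisubharmonic function on $\Omega$ whose complex Hessian is at least $c\,\delta^{-2\varepsilon}$ as a current, with $0<\varepsilon<\frac12$, then a subelliptic estimate of order $\varepsilon$ holds at $p$.

Let $G=\log\det(g_{i\bar j})$. By (H1), and by (3) applied to affine discs,
$$-C\le G\le C+2n\log(1/\delta).$$
The complex Hessian of $G$ is minus the Ricci tensor. So for $\beta<B/A$,
$$\partial\bar\partial G(X,\bar X)\gtrsim|X|_g^2\gtrsim\delta^{-2\beta}|X|^2.$$
For $z\in\Omega$ near $p$ and large $k_0$, define
$$\phi(z)=\sum_{k\ge k_0}k^{-3}\,G(z+2^{-k}\nu).$$
Since $\delta(z+2^{-k}\nu)\approx\delta(z)+2^{-k}$, the $k$-th term is $O(k^{-2})$. Thus $\phi$ is bounded and plurisubharmonic. The term with $2^{-k}\approx\delta(z)$ shows that its Hessian is at least $c\,\delta^{-2\beta}(\log(1/\delta))^{-3}$. So the criterion applies for every $\varepsilon<\beta$.

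### Sharpness

On $\{|z|^{2m}+|w|^2<1\}$ take the potential
$$\phi=-m\log\big((1-|w|^2)^{1/m}-|z|^2\big).$$
For $a\in\mathbb D$, the automorphism
$$(z,w)\longmapsto\Big(\frac{(1-|a|^2)^{1/(2m)}\,z}{(1-\bar aw)^{1/m}},\ \frac{w-a}{1-\bar aw}\Big)$$
changes $\phi$ by a pluriharmonic function. So it suffices to compute at $w=0$. With $x=(1-|z|^2)^{-1}$,
$$\phi=m\log x+x|w|^2+\frac{x^2+(m-1)x}{2m}|w|^4+O(|w|^6).$$
At $w=0$ the metric is $mx^2|dz|^2+x|dw|^2$. By invariance, the functions $\operatorname{artanh}|w|$ and $\operatorname{artanh}\big(|z|(1-|w|^2)^{-1/(2m)}\big)$ are Lipschitz for this metric. Hence the metric is complete.

In the unitary frame $e_1\parallel\partial_z$, $e_2\parallel\partial_w$, the expansion gives
$$R_{1\bar11\bar1}=-\frac2m,\qquad R_{1\bar12\bar2}=-\frac1m,\qquad R_{2\bar22\bar2}=-\frac2m-\frac{2(m-1)}{mx}.$$
Components not related to these by the Kähler symmetries vanish, by rotation invariance in $w$. So for unit vectors written in this frame,
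$$\operatorname{Bis}(X,Y)=-\frac2m\big(1+|\langle X,Y\rangle|^2\big)-\frac{4(m-1)}{mx}|X_2|^2|Y_2|^2.$$
Since $x\ge1$, we get $H\ge-4$ and $\operatorname{Bis}\le-2/m$. Thus $A/B=2m$. This completes the proof of Theorem A. ∎

### Theorem C

The mean of $|Z_\theta|_g^4$ in (2) is at least $4$. Hence $\operatorname{Bis}\le-B$ with $B=A'-A/2>0$. The two hypotheses say, respectively, that $A/B<2+\alpha$ and that $A/B<4$.

The domain is pseudoconvex by [O1]. Suppose the Levi form has a null vector $X\neq0$ at $p$. Let $\rho$ be a defining function with the regularity of the boundary. Choose $c_2\in\mathbb C$ so that the curve $\gamma(\zeta)=p+\zeta X+c_2\zeta^2\nu$ cancels the harmonic quadratic term of $\rho\circ\gamma$. In the first case $\rho\circ\gamma=O(|\zeta|^{2+\alpha})$, which contradicts Theorem A(2).

In the second case, $\rho\circ\gamma=P+O(|\zeta|^4)$ with $P$ a real homogeneous cubic. We have $\partial\rho(\gamma')=O(|\zeta|^2)$. So $\gamma'(\zeta)$ is within $O(|\zeta|^2)$ of a complex tangent vector at the boundary point nearest to $\gamma(\zeta)$. Pseudoconvexity gives $\Delta(\rho\circ\gamma)\ge-C|\zeta|^2$. The linear function $\Delta P$ is therefore nonnegative, and hence zero.

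Thus $P$ is harmonic, and adding a term $c_3\zeta^3\nu$ to $\gamma$ cancels it. Then $\rho\circ\gamma=O(|\zeta|^4)$, which again contradicts Theorem A(2). ∎

## 5. Proof of Theorem B

Write $|X|_b$ for the Bergman metric, $A^2(\Omega)$ for the Bergman space, and $\mathbb B$ for the unit ball of $\mathbb C^n$.

### Known kernel estimates

We use the standard nonisotropic estimates. In $\mathbb C^2$ they are due to Catlin [C2], McNeal [M1] and Nagel–Rosay–Stein–Wainger [NRSW]. For convex domains they are due to McNeal [M2]; see also [NPT] for the choice of extremal basis and [NPZ] for the metric.

Let $m$ bound the type. Locally near the boundary, for $z\in\Omega$ and small $t>0$, there are automorphisms $\psi_{z,t}$ of $\mathbb C^n$ with constant Jacobian and $\psi_{z,t}(0)=z$. They parametrize the Catlin or McNeal polydiscs $P(z,t)=\psi_{z,t}(\mathbb D^n)$. Put
$$v(z,t)=\operatorname{vol}P(z,t),\qquad |X|_{z,t}=|\psi_{z,t}'(0)^{-1}X|.$$
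The following hold with uniform constants.

* **(P1)** For $s\le t$, we have $P(z,s)\subset P(z,Ct)$, $\ v(z,s)\lesssim v(z,t)$, and $|X|_{z,t}\lesssim(s/t)^{1/m}|X|_{z,s}$. Also $v(z,2t)\lesssim v(z,t)$.
* **(P2)** If $a\in P(z,t)$, then $v(a,t)\approx v(z,t)$. For a small fixed $c>0$, the set $\psi_{z,\delta(z)}(c\mathbb B)$ lies in $\Omega$, and $\delta\approx\delta(z)$ on it.
* **(P3)** $K(z,z)\approx v(z,\delta(z))^{-1}$, and $|X|_b\approx|X|_{z,\delta(z)}$ at $z$.
* **(P4)** For $a\in\Omega$ close to $z$, put $t=\delta(z)+\delta(a)+\inf\{s:a\in P(z,s)\}$. Then
$$|K(z,a)|\lesssim\frac1{v(z,t)},\qquad|\partial_XK(z,a)|\lesssim\frac{|X|_{z,t}}{v(z,t)}.$$

Here and below, $\partial_X$ acts on the first variable of $K$. We also use that $K$ is smooth on $\overline\Omega\times\overline\Omega$ off the boundary diagonal [Be], and that the Bergman metric is complete [O2].

**Lemma 8.** *Uniformly for $z,a\in\Omega$ and vectors $X$ at $z$,*
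$$|K(z,a)|\lesssim K(z,z),\qquad|\partial_XK(z,a)|\lesssim K(z,z)\,|X|_b, \tag{13}$$
$$\int_\Omega\frac{|\partial_XK(z,a)|^2}{K(a,a)}\,dV(a)\lesssim|X|_b^2. \tag{14}$$
*Moreover, for each $z\in\Omega$ there is an injective holomorphic $\psi:\mathbb B\to\Omega$ with $\psi(0)=z$ and*
$$K(\psi(\zeta),\psi(\zeta))\approx K(z,z)\approx|\det\psi'(\zeta)|^{-2},\qquad|\psi'(0)X|_b\approx|X|. \tag{15}$$

*Proof.* Since $\Omega$ is bounded, $K(z,z)\gtrsim1$ and $|X|_b\gtrsim|X|$. By smoothness off the boundary diagonal, for (13) and (14) we need only treat $z$ near the boundary and $a$ near $z$. Then (13) follows from (P1), (P3) and (P4), because $t\ge\delta(z)$.

We also have $t\ge\delta(a)$ and $a\in P(z,Ct)$. Hence
$$K(a,a)^{-1}\approx v(a,\delta(a))\lesssim v(a,Ct)\lesssim v(z,t).$$
So the integrand in (14) is $\lesssim|X|_{z,t}^2/v(z,t)$. The set of $a$ with $2^k\delta(z)\le t<2^{k+1}\delta(z)$ has volume $\lesssim v(z,2^k\delta(z))$. By (P1) and (P3), it contributes $\lesssim2^{-2k/m}|X|_b^2$. Summing over $k\ge0$ gives (14).

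For (15), take $\psi(\zeta)=\psi_{z,\delta(z)}(c\zeta)$ when $z$ is near the boundary, and use (P1)–(P3). For the remaining $z$, use a Euclidean ball of fixed small radius. ∎

### The metric

Let $\mathcal H=L^2(\Omega,K(a,a)^{-1}dV(a))$. The weight is bounded, so
$$\Phi:\Omega\to\mathcal H,\qquad\Phi(z)=K(z,\cdot)$$
is holomorphic. The potential in Theorem B is $\|\Phi\|_{\mathcal H}^2$. Its complex Hessian is $|X|_g^2=\|\partial_X\Phi\|_{\mathcal H}^2$.

Fix $z\in\Omega$, take $\psi$ as in (15), and put $\Psi=\Phi\circ\psi$.

**Lemma 9.** *Let $D=\sum_{1\le|\alpha|\le2}c_\alpha\,\partial^\alpha|_{\zeta=0}$, and put $|D|^2=\sum|c_\alpha|^2$. Then $\|D\Psi\|_{\mathcal H}\approx|D|$, uniformly in $z$.*

*Proof. Upper bound.* By (15), every unit vector $f\in A^2(\Omega)$ satisfies $|f\circ\psi|^2\lesssim K(z,z)$ on $\mathbb B$. At any point $x$,
$$|X|_b^2\le K(x,x)^{-1}\sup_{\|f\|=1}|\partial_Xf(x)|^2.$$
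Cauchy's estimate and (15) therefore give $|\psi'(\zeta)X|_b\lesssim|X|$ on $\frac12\mathbb B$. By (14), $d\Psi$ is uniformly bounded on $\frac12\mathbb B$. Cauchy's estimate then bounds the second derivatives of $\Psi$ at $0$.

*Lower bound.* Assume $|D|=1$. Let $k\in A^2(\Omega)$ represent the functional $f\mapsto D(f\circ\psi)$. By the reproducing property, $D\Psi=\bar k$. We first show that
$$\|k\|_{A^2}^2\gtrsim K(z,z). \tag{16}$$

Choose a $b$-orthonormal basis $X_1,\dots,X_n$ at $z$. Define holomorphic functions of $a\in\Omega$ by
$$u_0(a)=\frac{K(a,z)}{K(z,z)},\qquad \tilde u_j(a)=\frac{\overline{\partial_{X_j}K(z,a)}}{K(z,z)},\qquad u_j=\tilde u_j-\tilde u_j(z)\,u_0\quad(1\le j\le n).$$
By (13), these functions are uniformly bounded on $\Omega$. For $1\le i,j\le n$ they satisfy
$$u_0(z)=1,\qquad\|u_0\|_{A^2}^2=K(z,z)^{-1},\qquad u_j(z)=0,\qquad\partial_{X_i}u_j(z)=\delta_{ij}.$$
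The last identity is the formula $b=\partial\bar\partial\log K$.

It follows that the functions $u_j\circ\psi$, $0\le j\le n$, have uniformly bounded 2-jets at $0$. By (15), the differential of $(u_1,\dots,u_n)\circ\psi$ at $0$ has uniformly bounded inverse. Solving first for the linear terms and then for the quadratic terms, we find a polynomial $Q$ of degree at most two, with uniformly bounded coefficients, such that $f=u_0\,Q(u_1,\dots,u_n)$ satisfies
$$\partial^\alpha(f\circ\psi)(0)=\bar c_\alpha\qquad(1\le|\alpha|\le2).$$
Then $\langle f,k\rangle=D(f\circ\psi)=1$, while $\|f\|_{A^2}^2\lesssim K(z,z)^{-1}$. This proves (16).

By the definition of $k$ and Cauchy's estimate,
$$K(z,z)\lesssim\|k\|_{A^2}^2=D(k\circ\psi)\lesssim\|k\circ\psi\|_{L^2(\mathbb B)}.$$
Changing variables and using (15), we conclude that
$$\|D\Psi\|_{\mathcal H}^2\ge\int_{\psi(\mathbb B)}\frac{|k(a)|^2}{K(a,a)}\,dV(a)\approx\frac{\|k\circ\psi\|_{L^2(\mathbb B)}^2}{K(z,z)^2}\gtrsim1.\qquad∎$$

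Applied to first-order operators, Lemma 9 and (15) show that $g$ is uniformly equivalent to the Bergman metric. So $g$ is a complete Kähler metric.

In the chart $\psi$, the Gauss equation at $0$ reads
$$-R(X,\bar X,Y,\bar Y)=\min_{Z\in\mathbb C^n}\big\|\partial_X\partial_Y\Psi(0)-\partial_Z\Psi(0)\big\|_{\mathcal H}^2.$$
The coefficient vector of $\partial_X\partial_Y$ has norm comparable to $|X||Y|$. By Lemma 9, the right side is therefore comparable to $|X|^2|Y|^2$, and hence to $|X|_g^2|Y|_g^2$, uniformly in $z$. This proves Theorem B. ∎

## 6. Existence fails for $n\ge3$

This obstruction is due to [FR, BG]. We include a short proof under the hypothesis of the Conjecture, that the curvature is pinched only near the boundary. Let
$$\Omega=\big\{|z_1|^6+|z_2|^6+|z_1z_2|^2+|z_3|^2+\dots+|z_n|^2<1\big\}.$$
This domain is bounded and pseudoconvex with real-analytic boundary, so it has finite type [DF2]. Suppose it has a complete Kähler metric satisfying (1) near the boundary.

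Consider the points $z^\epsilon=\sqrt{1-\epsilon}\,e_3$ for small $\epsilon>0$. For $j=1,2$, apply (3) to the disc $\zeta\mapsto z^\epsilon+\epsilon^{1/6}\zeta e_j$. The triangle inequality then gives $|e_1+e_2|_g\lesssim\epsilon^{-1/6}$ at $z^\epsilon$. By Lemma 1 there is a holomorphic $f:2\mathbb D\to\Omega$ with
$$f(0)=z^\epsilon,\qquad f'(0)=\lambda(e_1+e_2),\qquad\lambda\gtrsim\epsilon^{1/6}.$$
Now $f_1f_2=\lambda^2\zeta^2+O(\zeta^3)$. Averaging $|f_1f_2|^2+|f_3|^2<1$ over the unit circle gives $\lambda^4+1-\epsilon\le1$. So $\lambda\le\epsilon^{1/4}$, a contradiction for small $\epsilon$.
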